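\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\LL}{\mathscr L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\adeg}{\widehat{\deg}}
\newcommand{\avol}{\widehat{\mathrm{vol}}}
\newcommand{\ach}{\widehat{\mathrm{ch}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{bigtheorem}{Theorem}
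\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}

\begin{document}
\title{$p$-adic arithmetic volumes of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the crystalline Frobenius to define $p$-adic arithmetic Chern numbers of Gauss-Manin bundles, and prove a $p$-adic counterpart of the Maillot-R\"ossler conjecture for semi-abelian schemes with multiplication by an abelian number field. It follows that the $p$-adic arithmetic volumes of Siegel varieties of every genus, and of unitary Shimura varieties of every signature over abelian CM fields, are explicit sums of logarithmic derivatives of Kubota-Leopoldt $L$-functions at negative integers. The formulas hold up to $\log_p u$, for a single $u\in\Q^\times\otimes\Q$ independent of $p$.
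\end{abstract}

\maketitle

\section{Introduction}

The arithmetic volume of a Shimura curve over $\Q$ is governed by $\zeta'(-1)/\zeta(-1)$. We show that when the Hodge metric is replaced by the crystalline Frobenius, the zeta function of Riemann is replaced by that of Kubota and Leopoldt. The formula is proved in every dimension, for both compact and noncompact Shimura varieties.

\subsection{$p$-adic arithmetic degrees}\label{ss:intro degree}

Let $S$ be a finite set of primes containing $2$. Let $B$ be a smooth projective $\Z[1/S]$-scheme of relative dimension $d$, and let $\Delta\subset B$ be a relative simple normal crossing divisor, possibly empty. Fix an integer $n\ge 2$ and a class $c\in \CH^{d+1-n}(B)_\Q$.

A vector bundle $V$ on $B_\Q$ determines an \emph{intersection line}
\[
\Lambda(V)=\langle \ch_n(V)\cdot c\rangle
\]
over $\Q$, generalizing the Deligne pairing. In Arakelov theory one puts a norm on this line, and the arithmetic intersection number is $-\log\|s\|$ for an integral generator $s$.

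Suppose that $V$ has an integrable connection with logarithmic poles along $\Delta$, admitting a Frobenius structure at every $p\notin S$. In \S\ref{s:logs} we construct a substitute for $\log\|\cdot\|$, namely a function
\[
\lambda_p:\Lambda(V)_{\Q_p}\to\Q_p \qquad\text{with}\qquad \lambda_p(us)=\lambda_p(s)+\log_p u .
\]
Here $\log_p p=0$. Frobenius acts on cycle classes of codimension $n-1$ by $p^{n-1}$, and we deduce from this that $\Lambda(F^{r*}V)$ carries such a function to a precision that grows with $r$. As $F^{r*}V\cong V$ for suitable $r$, one can pass to the limit. No Hodge filtration on $V$ is used. The construction involves some auxiliary homotopies (Definition \ref{def:datum}), but the theorems below hold for every choice of them.

For $s\in\Lambda(V)$, the \emph{$p$-adic arithmetic degree}
\[
\adeg\big(\ach_n(V)\cdot c\big)=\big(-\lambda_p(s)\big)_{p\notin S}\in
\cR_S:=\Big(\prod_{p\notin S}\Q_p\Big)\Big/\log(\Q^\times\otimes\Q)
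\]
is independent of $s$. A formula in $\cR_S$ says that there is one rational $s$ for which the formula holds exactly at all $p\notin S$.

\subsection{Abelian schemes}

Let $\varpi$ be the Teichm\"uller character. For a primitive Dirichlet character $\chi$ with $\chi(-1)=(-1)^n$, the Kubota-Leopoldt function satisfies
\[
L_p(1-n,\chi\varpi^n)=(1-\chi(p)p^{n-1})L(1-n,\chi)\neq0,
\]
and we abbreviate
\[
\LL(n,\chi)=\left(\frac{L_p'(1-n,\chi\varpi^n)}{L_p(1-n,\chi\varpi^n)}\right)_{p\notin S}\in\cR_S\otimes\Q(\chi).
\]

Let $E$ be an abelian number field unramified outside $S$, and suppose that $B$ is an $\co_E$-scheme. Let $A\to B$ be a semi-abelian scheme with an action of $\co_E$, abelian over $B\smallsetminus\Delta$. Denote by $H$ the canonical extension of its first de Rham cohomology, and by $\omega\subset H$ the Hodge bundle. They decompose into eigenbundles $\omega_\sigma\subset H_\sigma$ indexed by $\sigma\in\Gal(E/\Q)$.

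\begin{bigtheorem}\label{A}
If $\Delta\ne\emptyset$, assume that $S$ is sufficiently large. For every character $\chi$ of $\Gal(E/\Q)$ with $\chi(-1)=(-1)^n$,
\[
\sum_\sigma\chi(\sigma)\,\adeg\big(\ach_n(H_\sigma)\cdot c\big)
=-\LL(n,\chi)\sum_\sigma\chi(\sigma)\deg\big(\ch_{n-1}(\omega_\sigma)\cdot c\big).
\]
\end{bigtheorem}

This is Theorem \ref{thm:abelian} below. Theorem \ref{thm:families} is a similar formula for the total cohomology of any smooth projective family.

The archimedean model for Theorem \ref{A} is the conjecture of Maillot and R\"ossler \cite{MR}, which they prove for abelian schemes and Dirichlet characters by means of equivariant analytic torsion. The excluded degree $n=1$ is that of the Gross-Koblitz formula \cite{GK} and of the $p$-adic Chowla-Selberg formula of Ogus \cite{Ogus}. Functions like $\lambda_p$ are the metrics in Besser's $p$-adic Arakelov theory of arithmetic surfaces \cite{Bes2}. We know of no earlier $p$-adic formula in degree $n\ge2$, even for the modular curve. Note that the main conjecture of Iwasawa theory determines $L_p$ only up to a unit, and so does not determine $\LL(n,\chi)$.

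\subsection{Shimura varieties}

On a toroidal compactification of a Siegel or unitary Shimura variety of dimension $d$, the $(d+1)$-fold Deligne pairing of the logarithmic canonical bundle $\mathcal K$ is a product of lines $\Lambda(H_\sigma)$. It therefore has a $p$-adic arithmetic degree, the \emph{$p$-adic arithmetic volume} $\avol(\mathcal K)$. Theorem \ref{thm:volume} computes it for all genera, all signatures, and all abelian fields $E$. The following cases are Corollary \ref{cor:examples}.

\begin{bigtheorem}\label{B}
Let $S$ be sufficiently large.
\begin{enumerate}
\item For a unitary Shimura variety of signature $(d,1)$ over the imaginary quadratic field with character $\chi$,
\[
\avol(\mathcal K)=-(d+1)\deg(\mathcal K^d)\sum_{n=2}^{d+1}\LL(n,\chi^n).
\]
\item For the Siegel variety of genus $g$, choose polynomials $P_k$ in the Chern classes of $\omega$ such that $c_1(\omega)^{d+1}=\sum_{k=1}^g2\,\ch_{2k}(\omega)P_k$ identically. Then
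\[
\avol(\det\omega)=-\sum_{k=1}^g\LL(2k,1)\deg\big(\ch_{2k-1}(\omega)P_k\big).
\]
\end{enumerate}
\end{bigtheorem}

For a unitary Shimura curve $\mathcal K=\det\omega$, and we obtain
\[
\avol(\det\omega)=-\deg(\det\omega)\cdot\frac{2\zeta_p'(-1)}{\zeta_p(-1)},
\qquad \zeta_p(s)=L_p(s,\varpi^2).
\]
This has the same coefficient as Theorem A of Howard \cite{How}, which rests on the work of Bost, K\"uhn \cite{Kuhn}, and Kudla-Rapoport-Yang \cite{KRY}. Archimedean volumes in higher dimension are computed in \cite{BH,Guo,Hor,JvP}, and function field analogues in \cite{FYZ}. In contrast with \cite{How}, we do not determine the contributions of the bad primes, which vanish in $\cR_S$. Our method does not apply to nonabelian fields $E$.

\subsection{Outline of the proof}

In \S\ref{s:logs} we construct $\lambda_p$ from syntomic Chern classes. The starting point is the vanishing of the crystalline Chern classes of a crystal; compare with \cite{Bhatt}.

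In \S\ref{s:covers} we compute $\lambda_p$ on the cohomology of a family of cyclic covers, that is, on the de Rham cohomology of the powers $\cL^j$ of a rank one connection. Increasing $j$ by the degree of the cover changes the answer by explicit terms $x^{n-1}\log_px$. The main point is that the answer is also $p$-adically continuous in $j$, and these two properties determine it. For $n=1$, such continuity is Dwork's Boyarsky principle \cite{Boy}, and the complex periods of these covers are computed in \cite{ST,Fre}. In our setting there is no family of connections interpolating the $\cL^j$. We use instead that $p^M$-th powers of sections are horizontal modulo $p^M$, so that their Koszul complexes give relations among crystals modulo $p^M$.

In \S\ref{s:abelian} we apply this to the quotient of $A$ by a group of roots of unity. The passage from total cohomology to $H^1$ follows \cite{MR}, and the passage to volumes in \S\ref{s:volumes} follows K\"ohler \cite{Koh}.

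\section{Frobenius logarithms}\label{s:logs}

Let $B$, $\Delta$, $n$, and $c$ be as in \S\ref{ss:intro degree}. For a prime $p\notin S$ write $B_N=B\otimes\Z/p^N$ and $\bar B=B_1$, and let $F$ be the absolute Frobenius of $\bar B$.

\subsection{Intersection lines}

A \emph{virtual object} of an exact or stable category is a point of its $K$-theory space. Paths are always taken up to homotopy, as in \cite{Del}. A finite filtration gives a path from an object to the sum of its graded pieces. For a bifiltered object, the two resulting paths to the sum of the bigraded pieces agree.

Let $R$ be $\Z_p$ or a field of characteristic $0$. An \emph{$R$-line} is a torsor under $R^\times\otimes\Q$. In Beilinson motivic cohomology \cite{CD}, the Chern character, followed by product with $c$ and pushforward, gives a map
\[
K(B_R)\xrightarrow{\ch_n}R\Gamma_{\mathcal M}(B_R,\Q(n))[2n]
\xrightarrow{\int_c}R\Gamma_{\mathcal M}(R,\Q(1))[2]=(R^\times\otimes\Q)[1].
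\]
It assigns an $R$-line $\Lambda(V)$ to each virtual perfect complex $V$, compatibly with sums, paths, and change of $R$. As the Chern character is multiplicative,
\begin{equation}\label{scalar}
u\in R^\times\text{ acts on }\Lambda(V)\text{ by }u^{\delta(V)},
\quad\text{where }\delta(V)=\deg(\ch_{n-1}(V)\cdot c).
\end{equation}
A \emph{logarithm} on a $\Q_p$-line is a $\Q_p$-valued function $\lambda$ with $\lambda(us)=\lambda(s)+\log_pu$.

\subsection{The syntomic Chern character}

Consider the Zariski site of pairs $(U,T)$ in which $U$ is a smooth affine $\F_p$-scheme, and $T$ is its PD envelope in a smooth affine $\Z/p^N$-scheme. The PD de Rham complex $\Omega_T^\bullet$ functorially computes the crystalline cohomology of $U$ over $\Z/p^N$, on which Frobenius acts by $\varphi$. Set
\[
\cS_N(U,T)=\mathrm{fiber}\big(p^n-\varphi:\Omega_T^{\ge n}\to R\Gamma_\crys(U)\big).
\]
A smooth $\Z/p^N$-scheme $X$ defines a sheaf $(U,T)\mapsto X(T)$, and $\cS_N(X)$ is its usual syntomic complex. For $X$ smooth over $\Z_p$ put $\cS(X)=\varprojlim\cS_N(X_N)$.

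If $G$ is a product of general linear groups, the de Rham cohomology of $BG$ is the polynomial ring on the Chern classes. Its part of degree $2i$ has Hodge type $(i,i)$, and $\varphi$ acts on it by $p^i$. Hence
\begin{equation}\label{BG}
H^{2n}(\cS(BG))=H^{2n}_\dR(BG),\qquad H^{2n-1}(\cS(BG))=H^{2n-2}_\dR(BG).
\end{equation}
Choose a cocycle on $B\GL$ representing $n!\,\ch_n$. As $K$-theory is locally $\Z\times B\GL^+$, the method of Gillet \cite{Gil} turns this into pointed maps
\[
\mathrm{s}:K(T)\to\cS_N(U,T)[2n],
\]
natural in $(U,T)$ and $N$. By \eqref{BG}, they are additive up to a natural homotopy.

On smooth $\Z_p$-schemes there is a regulator $\reg:R\Gamma_{\mathcal M}(-,\Q(n))\to\cS\otimes\Q$. It is the rigid syntomic regulator \cite{Bes1,DM}, followed by the map from rigid to crystalline cohomology. The rigid syntomic regulator is compatible with Chern classes, products, and pushforward, and on $\Z_p^\times$ it is a nonzero multiple of $\log_p$. We scale $\reg$ so that $\reg\circ\ch_n$ is homotopic to $\mathrm{s}$, and fix a homotopy.

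Put $C=R\Gamma_\crys(\bar B/\Z_p)$ and $\cS(B)=\cS(B_{\Z_p})$, and let $\partial:C[-1]\to\cS(B)$ be the boundary map. By the Weil conjectures $p^n$ is not an eigenvalue of $\varphi$ on $H^{2n-1}(C)$, so $\partial$ induces
\[
H^{2n-2}_\dR(B_{\Q_p})/(p^n-\varphi)\mathrm{Fil}^n\cong H^{2n-1}(\cS(B))_\Q .
\]
The linear form $a(x)=\mathrm{tr}(x\cup c)$ kills $\mathrm{Fil}^n$ and satisfies $a\varphi=p^{n-1}a$, so it is defined on this quotient. By the properties of the regulator, we may rescale $a$ by a nonzero constant, depending only on $n$ and $p$, so that $a\circ\reg=\log_p\circ\int_c$ on $H^{2n-1}_{\mathcal M}(B_{\Z_p},\Q(n))$. We need these identities at the level of complexes.

\begin{definition}\label{def:datum}
A \emph{trace datum} is a map $\alpha:\cS(B)[2n-1]\to\Q_p$ inducing $a$, together with homotopies
\[
\eta:\alpha\partial\varphi\simeq p^{n-1}\alpha\partial,
\qquad \iota:\alpha\circ\reg\simeq\log_p\circ\textstyle\int_c .
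\]
\end{definition}

Trace data exist because $\Q_p$ is injective. The map $\alpha$ is unique up to homotopy, and the choices of $\eta$ and $\iota$ are torsors under
\begin{equation}\label{choices}
\Hom\big(H^{2n-1}_\dR(B_{\Q_p}),\Q_p\big)
\quad\text{and}\quad\Hom\big(\CH^n(B_{\Z_p})_\Q,\Q_p\big).
\end{equation}

Fix a trace datum. As $\cS(B)$ and $C$ are perfect, we may take $\alpha$ and $\eta$ to have values in a fractional ideal $\fa\subset\Q_p$. A virtual perfect complex $V$ on $B_N$ then determines an $\fa/p^N\fa$-torsor
\[
\cT_N(V)=\alpha(\mathrm{s}(V)).
\]
If $V$ lifts to $B_{\Z_p}$, then $\iota$ identifies the $\Q_p$-torsor $\alpha(\mathrm{s}(V))$ with the pushout of $\Lambda(V)$ along $\log_p$. A point of $\cT_N(V)$ thus gives a logarithm on $\Lambda(V)$ modulo $p^N\fa$.

\subsection{Contraction by Frobenius}

By a \emph{crystal} we mean a crystal of perfect complexes on the logarithmic crystalline site of $(\bar B,\Delta)$, over $\Z_p$ or $\Z/p^N$; see \cite{Kato} and \S1 of \cite{Bei}. We use the same letter for its value on $B_{\Z_p}$ or $B_N$. The cohomology sheaves of a crystal over $\Z_p$ are \emph{coherent crystals}, that is, coherent sheaves with a topologically quasi-nilpotent integrable logarithmic connection.

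\begin{proposition}\label{prop:contraction}
For $r\ge2N$, every virtual crystal $V$ over $\Z/p^N$ determines a point $\tau_r(V)\in\cT_N(F^{r*}V)$. These points are preserved by paths of virtual crystals and by reduction in $N$. Moreover $\tau_r(0)=0$ and $\tau_r(F^*V)=\tau_{r+1}(V)$.
\end{proposition}

\begin{proof}
First let $V$ be a crystal without poles, and $r\ge N$. Denote by $\bar B^\crys$ the sheaf $(U,T)\mapsto\bar B(U)$. The \v{C}ech nerve of the covering $B_N\to\bar B^\crys$ consists of the PD envelopes of the diagonals, and its \v{C}ech complex with coefficients in $\Omega^q$ is acyclic for $q>0$ by \S2 of \cite{BdJ}. Hence
\[
\cS_N(\bar B^\crys)=(C/p^N)[-1].
\]
Under this identification $F$ acts by $\varphi$, and restriction to $B_N$ is $\partial$. The values of $V$ on all $T$ over $\bar B^\crys$ give a point $\mathrm{s}(V)$ of $(C/p^N)[2n-1]$, and
\[
\cT_N(F^{r*}V)=\alpha\partial\varphi^r\mathrm{s}(V).
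\]
Now $\eta_r=\sum_{i=0}^{r-1}p^{(n-1)i}\eta\varphi^{r-1-i}$ is a homotopy from $\alpha\partial\varphi^r$ to $p^{(n-1)r}\alpha\partial$, and the latter is zero modulo $p^N$. This trivializes the torsor, and defines $\tau_r(V)$. The last assertion follows from $\eta_{r+1}\equiv\eta_r\varphi$.

In general we use Frobenius to remove the poles. If $x$ lies in the PD ideal of $T$ then
\begin{equation}\label{power}
(y+x)^{p^N}=y^{p^N}\quad\text{for all }y\in\co_T .
\end{equation}
Given $u:U\to\bar B$, lift to $T$ the pullbacks of local equations of the components of $\Delta$, and take $p^N$-th powers. By \eqref{power}, these are charts for a canonical log structure on $T$, lifting the one induced on $U$ by $F^N\circ u$. Evaluating $V$ on these thickenings defines a crystal $\Psi_N(V)$ without poles. The functor $\Psi_N$ is exact and commutes with $F^*$. The logarithmic crystal underlying $\Psi_N(V)$ is $F^{N*}V$, and $\Psi_{N+1}\equiv F^*\Psi_N$ modulo $p^N$. We put $\tau_r(V)=\tau_{r-N}(\Psi_N(V))$.
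\end{proof}

Let $\cI$ be the category of logarithmic connections on $B_{\Q_p}$ that are locally free with nilpotent residues, and are generic fibers of coherent crystals. It is abelian, stable under $F^*$, and its objects have finite length. Their de Rham Chern classes vanish, by Appendix B of \cite{EV}. Call a crystal over $\Z_p$ \emph{admissible} if the cohomology sheaves of its generic fiber lie in $\cI$. For such a $V$, the point $\tau_r(V)$ gives a logarithm
\[
\lambda^{(r)}_V:\Lambda(F^{r*}V)_{\Q_p}\to\Q_p/p^{\lfloor r/2\rfloor}\fa .
\]

\begin{lemma}\label{lem:additive}
The logarithms $\lambda^{(r)}_V$ are additive in exact triangles of admissible crystals.
\end{lemma}

\begin{proof}
A triangle gives a path from its middle term to a direct sum, so we need only treat direct sums. The additivity homotopy of $\mathrm{s}$ is defined on the whole site, and hence preserves the points $\tau_r$. By \eqref{BG} for $\GL\times\GL$, it differs from the additivity homotopy of $\reg\circ\ch_n$ by a polynomial of degree $n-1>0$ in the de Rham Chern classes of the two summands. This polynomial vanishes.
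\end{proof}

A \emph{torsion} crystal is one with zero generic fiber. It has a class in $K_0(\bar B)$, and its intersection line over $\Q_p$ has a canonical element $1$.

\begin{lemma}\label{lem:torsion}
Fix $N$ and a finitely generated subgroup $\Gamma\subset K_0(\bar B)$. If $r$ is large, then $\lambda^{(r)}_V(1)\equiv0\pmod{p^N\fa}$ for all torsion crystals $V$ with class in $\Gamma$.
\end{lemma}

\begin{proof}
For a coherent sheaf $\mathcal G$ on $\bar B$, the canonical connection makes $F^*\mathcal G$ a torsion crystal. By Lemma \ref{lem:additive}, for $r\ge 2N$ the rule $\mathcal G\mapsto\lambda^{(r)}_{F^*\mathcal G}(1)$ defines a homomorphism
\[
\epsilon_r:K_0(\bar B)\to\Q_p/p^N\fa,\qquad \epsilon_{r+1}=\epsilon_r\circ F^* .
\]
A torsion crystal is built from shifts of coherent crystals killed by $p$, and the Frobenius pullback of such a crystal has the canonical connection. Thus $\lambda_V^{(r+1)}(1)=\epsilon_r([V])$.

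The structure sheaf of a component of $\bar B$ is the cone of $p$ on a trivial crystal, and so is killed by $\epsilon_r$. We may therefore assume that $\Gamma$ consists of classes of rank $0$. On these classes $\prod_{i=1}^d(F^*-p^i)=0$, because $F^*$ acts by $p^i$ on the $i$-th graded piece of the filtration by codimension. So we may enlarge $\Gamma$ to be $F^*$-stable, and then $F^{d*}\Gamma\subset p\Gamma$. Since $\epsilon_{2N}(\Gamma)$ is a finite $p$-group, $\epsilon_r(\Gamma)=0$ for large $r$.
\end{proof}

\subsection{Passage to the limit}

\begin{lemma}\label{lem:K1}
Any two paths in $K(\cI)$ with the same endpoints induce the same isomorphism of intersection lines.
\end{lemma}

\begin{proof}
By d\'evissage, $K_1(\cI)$ is generated by horizontal automorphisms. After extending scalars, such an automorphism preserves a filtration by subconnections and is scalar on the graded pieces. These have nilpotent residues, hence $\delta=0$, and we apply \eqref{scalar}.
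\end{proof}

Call a virtual object $V$ of $\cI$ \emph{periodic} if $F^{f*}[V]=[V]$ in $K_0(\cI)$ for some $f\ge1$. Lemma \ref{lem:K1} then identifies $\Lambda(F^{r*}V)$ with $\Lambda(V)$ whenever $f\mid r$.

\begin{proposition}\label{prop:limit}
Let $V$ be periodic, and let $V^\circ$ be a virtual admissible crystal with generic fiber $V$. As $r\to\infty$ through multiples of $f$, the $\lambda^{(r)}_{V^\circ}$ converge to a logarithm $\lambda_p$ on $\Lambda(V)$. It is independent of $V^\circ$, and compatible with sums and with paths in $K(\cI)$.
\end{proposition}

\begin{proof}
A path in $K(\cI)$ is composed of finitely many paths coming from short exact sequences. Each of these lifts to an exact sequence of coherent crystals, and any two lattices in the same object differ by torsion crystals. By Lemmas \ref{lem:additive} and \ref{lem:torsion}, a path between the generic fibers of two virtual crystals therefore preserves $\lambda^{(r)}$ up to an error that tends to $0$. Applying this to $F^{f*}V^\circ$ and $V^\circ$ gives $\lambda^{(r+f)}_{V^\circ}-\lambda^{(r)}_{V^\circ}\to0$. All the claims follow.
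\end{proof}

Now let $V$ be a virtual logarithmic connection on $B_\Q$ that is periodic at every $p\notin S$. For any $s\in\Lambda(V)$, set
\[
h(V)=(\lambda_p(s))_{p\notin S}=-\adeg\big(\ach_n(V)\cdot c\big)\in\cR_S .
\]
This is additive in exact sequences of connections.

\begin{lemma}\label{lem:universal}
Let $V_1,\dots,V_k$ be logarithmic connections on $B_\Q$. Assume that at every $p\notin S$ each comes from a locally free crystal isogenous to one of its iterated Frobenius pullbacks. If $x$ is a virtual representation of $G=\prod\GL_{\mathrm{rank}V_i}$, then $h(x(V_1,\dots,V_k))$ depends only on the polynomial $\ch_n(x)$.
\end{lemma}

\begin{proof}
Suppose $\ch_n(x)=0$, and choose a null-homotopy of the motivic class $\ch_n(x)$ on $BG$ over $\Z$. It gives an element $s(V)\in\Lambda(x(V))$, natural in the $G$-torsor $V$ and in the base ring. In particular $s(V)$ is rational, and an isogeny $F^{r*}V\to V$ carries $s(F^{r*}V)$ to $s(V)$.

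By \eqref{BG} we may also choose a null-homotopy of $\mathrm{s}(x)$ in $\cS(BG)$. As it is defined on the whole site, the point it gives in $\cT_N(x(F^{r*}V))$ is $\tau_r$. It differs from the regulator of the motivic null-homotopy by a polynomial of degree $n-1$ in Chern classes, which vanishes on $F^{r*}V$. Hence $\lambda^{(r)}(s(F^{r*}V))=0$, and so $\lambda_p(s(V))=0$.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $(B',\Delta',c')$ be another triple as in \S\ref{ss:intro degree}, and let $\rho:B'\to B$ be generically finite and surjective, with $\rho^{-1}(\Delta)=\Delta'$ as sets and $\rho_*c'=c$. For any trace data on $B$, there are trace data on $B'$ such that $h(\rho^*V)=h(V)$ for all $V$.
\end{lemma}

\begin{proof}
The projection formula identifies $\Lambda(\rho^*V)$ with $\Lambda(V)$. Composing a trace datum on $B'$ with $\rho^*$ gives one on $B$, for which the logarithms agree. As $\rho^*$ is injective on de Rham cohomology and on rational Chow groups, \eqref{choices} shows that every trace datum on $B$ arises in this way, up to homotopy.
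\end{proof}

\section{Families of cyclic covers}\label{s:covers}

Fix an integer $m\ge2$ invertible in $\Z[1/S]$. In this section we compute $h$ on the eigenspaces of the cohomology of a family of $\mu_m$-covers.

\subsection{The formula}\label{ss:setup}

Let $\pi:Y\to B$ be a projective, log smooth, saturated morphism of fine saturated log schemes. In particular it is flat, and of Cartier type modulo $p$. Let $D=\sum D_i$ be a divisor on $Y$. We assume that in a neighborhood of $D$ the morphism $\pi$ is smooth, $D$ has simple normal crossings relative to $B$, and the log structure is defined by $D+\pi^*\Delta$. Write $\Omega^\bullet$ for the relative logarithmic de Rham complex.

Fix a line bundle $\cL$ and an isomorphism $\cL^m\cong\co(\sum a_iD_i)$ with all $a_i\ge0$. Each line bundle
\[
\cN=\cL^j\big(\textstyle\sum k_iD_i\big)
\]
inherits an integrable logarithmic connection, with residue $-x_i$ along $D_i$, where $x_i=ja_i/m+k_i$. We call the $x_i$ the \emph{exponents} of $\cN$, and set
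\[
R(\cN)=R\pi_*(\Omega^\bullet\otimes\cN),\qquad
b(\cN)=\sum_q(-1)^q\,q\,\delta\big(R\pi_*(\Omega^q\otimes\cN)\big).
\]

On a logarithmic PD thickening each $\co(D_i)$ lifts canonically, and $m$-th roots of line bundles lift uniquely. Thus $\cN$ is a crystal on $Y_{\F_p}$, with $F^*\cN\cong\cN^p$. Crystalline pushforward along $\pi$ preserves crystals of perfect complexes and is computed by de Rham cohomology; see \S6 of \cite{Kato} and \S1 of \cite{Bei}. Hence $R(\cN)$ is a crystal, with a Frobenius map $\Phi:F^*R(\cN)\to R(\cN^p)$.

For $j\in\Z/m$, let $\cL_j$ be the twist of $\cL^j$ with exponents in $(-1,0]$, and put $V_j=R(\cL_j)_\Q$. The sum $\bigoplus\cL_j$ is the structure sheaf of a Kummer \'etale $\mu_m$-cover $Y'\to Y$. The morphism $Y'_\Q\to B_\Q$ is proper, log smooth, and exact, so by Corollary 7.2 of \cite{IKN} its Hodge spectral sequence degenerates, with locally free terms. In particular the cohomology sheaves of $V_j$ are locally free.

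For a continuous function $\phi(y)$ on $\Z_p$, let $\Sigma\phi$ be the unique continuous function with
\[
\Sigma\phi(0)=0,\qquad\Sigma\phi(y+1)-\Sigma\phi(y)=\phi(y).
\]
We apply this to $\phi_0(y)=y^{n-1}$ and to $\phi_1(y)=y^{n-1}\log_py$, which is continuous because $n\ge2$. For $x\in\Q$ let $\{x\}\in(0,1]$ be its representative modulo $\Z$.

\begin{theorem}\label{thm:covers}
Each $V_j$ is periodic at every $p\notin S$. There are $e_i,b_0\in\Q$ and $h_0\in\cR_S$, independent of $j$, such that
\begin{align*}
h(V_j)&=h_0+\sum_ie_i\cdot\Sigma\phi_1(\{ja_i/m\}),\\
b(\cL_j)&=b_0-\sum_ie_i\cdot\Sigma\phi_0(\{ja_i/m\}).
\end{align*}
\end{theorem}

The proof is completed in \S\ref{ss:congruence}.

\subsection{Changing the exponents}

Let $\Omega^q_i$ be the sheaf of relative $q$-forms on $D_i$ with logarithmic poles along the other components of $D$. Let $T_i$ be the dual of $\Omega_i^1$, and define
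\[
e_i=\frac1{(n-1)!}\deg_{D_i}\big(c_{\mathrm{top}}(T_i)\cdot D_i^{n-1}\cdot\pi^*c\big).
\]

Write $\Omega^*$ for the virtual bundle $\sum(-1)^q\Omega^q$. The Hodge filtration gives a path from $R(\cN)$ to $R\pi_*(\Omega^*\otimes\cN)$. Contraction $\xi$ with the logarithmic vector field normal to $D_i$ gives exact sequences
\begin{equation}\label{residue}
0\to\Omega_i^q\to\Omega^q|_{D_i}\xrightarrow{\xi}\Omega_i^{q-1}\to0 .
\end{equation}
They define a path from $\Omega^*(-D_i)$ to $\Omega^*$ in $K(Y)$, and hence a path $\theta_i$ from $R(\cN(-D_i))$ to $R(\cN)$ in $K(B)$.

\begin{lemma}\label{lem:step}
Suppose that the exponent $x_i$ of $\cN$ is nonzero.
\begin{enumerate}
\item The inclusion $R(\cN(-D_i))\to R(\cN)$ is a quasi-isomorphism over $\Q$. If it is used to identify the intersection lines, then $\theta_i$ is multiplication by $x_i^{e_ix_i^{n-1}}$.
\item We have $b(\cN)-b(\cN(-D_i))=-e_ix_i^{n-1}$.
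\item The class in $K_0(\bar B)$ of the cone of the inclusion lies in a finitely generated subgroup independent of $\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quotient of the two de Rham complexes is $\Omega^\bullet\otimes\cN|_{D_i}$, on which Cartan's formula gives $\nabla\xi+\xi\nabla=-x_i$. Put $Q^q=\Omega^q_i\otimes\cN$. Over $\Q$ the quotient is therefore the direct sum of the complexes $Q^q\to\nabla Q^q$, and $\xi:\nabla Q^q\cong Q^q$ turns each differential into multiplication by $-x_i$. All these maps are $\co_B$-linear. It follows that the quotient is acyclic, and that the path given by acyclicity differs from $\theta_i$ by the scalar $-x_i$ acting on
\[
W=\sum_q(-1)^qR\pi_*Q^q .
\]

For $k\ne i$ the bundle $\Omega^1_i$ has a trivial quotient on $D_i\cap D_k$, so $c_{\mathrm{top}}(T_i)\cdot D_k=0$. As $c_1(\cN)=\sum x_kD_k$, Grothendieck-Riemann-Roch for $D_i\to B$ gives
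\[
\ch(W)=\pi_*\big(c_{\mathrm{top}}(T_i)\,e^{x_iD_i}\big).
\]
Thus $\delta(W)=e_ix_i^{n-1}$, and (1) follows from \eqref{scalar}. By \eqref{residue} the difference in (2) is $-\delta(W)$.

As $\theta_i$ is defined over $\Z_p$, the localization sequence shows that the class in (3) is $\pm\mathrm{ord}_p(x_i)[W|_{\bar B}]$. The classes of all the $\cN$ generate a finitely generated subgroup of $K_0(Y)$, because line bundles are unipotent there. This proves (3).
\end{proof}

\subsection{Frobenius modulo $p^M$}

Now let $\cN$ be any line bundle on $Y$. By \eqref{power}, the bundle $\cN^{p^M}$ is canonically a crystal over $\Z/p^M$, and the $p^M$-th power of any section of $\cN$ is horizontal. Frobenius pullback raises both to the $p$-th power. For $\cN=\cL^k$ this crystal is the reduction of the crystal $\cL^{kp^M}$ of \S\ref{ss:setup}.

Denote by $R_M(\cN)$ the pushforward of $\cN^{p^M}$, a crystal over $\Z/p^M$. For a fixed $r$, set
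\[
C_M(\cN)=\mathrm{cone}\big(\Phi^r:F^{r*}R_M(\cN)\to R_M(\cN^{p^r})\big),
\]
regarded as a perfect complex on $B_M$.

\begin{lemma}\label{lem:bounded}
There is an $e$, independent of $M$ and $\cN$, such that $p^e$ kills $C_M(\cN)$. For $M>e$ it also kills the cone of $\Phi^r$ on $R(\cL^{kp^M})$ over $\Z_p$.
\end{lemma}

\begin{proof}
Locally on $Y$ the crystal $\cN^{p^M}$ is trivial, compatibly with Frobenius. As $\pi$ is of Cartier type, Frobenius on the sheaf-theoretic crystalline complex of the trivial crystal is invertible up to a fixed power of $p$; see (2.24) of \cite{HK}. The cohomology sheaves of $C_M(\cN)$ are therefore killed by a fixed $p^{e_0}$, and lie in a fixed range of degrees. This gives the first claim. If $\mathcal H$ is a cohomology sheaf of the cone over $\Z_p$, then $\mathcal H/p^M$ embeds into a cohomology sheaf of $C_M(\cL^k)$. For $M>e_0$, Nakayama's lemma gives $p^{e_0}\mathcal H=0$.
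\end{proof}

Lemmas \ref{lem:step} and \ref{lem:bounded} show that $F^*V_j\cong V_{pj}$ over $\Q_p$. Since $F^*$ multiplies residues by $p$, the residues of the cohomology sheaves of $V_j$ are nilpotent. Thus $R(\cL_j)$ and $R(\cL^j)$ are admissible for $j\ge0$, and $V_j$ is periodic.

\begin{lemma}\label{lem:lift}
Let $M>3e$.
\begin{enumerate}
\item If a perfect complex $Q$ on $B_M$ is killed by $p^e$, then its reduction modulo $p^{M-e}$ lifts to a perfect complex on $B_{\Z_p}$ killed by $p^e$.
\item If $Q$ and $Q'$ are perfect complexes on $B_{\Z_p}$ and $p^e$ kills $Q$, then the reduction modulo $p^{M-e}$ of any map $Q|_{B_M}\to Q'|_{B_M}$ lifts to $B_{\Z_p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The obstruction to lifting $Q$ to $B_{2M}$ lies in $\mathrm{Ext}^2(Q,Q)$. By functoriality, the obstruction to lifting $Q|_{B_{M-e}}$ to $B_{2M-2e}$ is $p^e$ times its reduction, and so vanishes. Choose a lift, and represent its derived endomorphisms by a differential graded algebra with free terms over $\Z/p^{2M-2e}$. In this algebra $p^e=dz+p^{M-e}v$ for some $z$ and $v$. That is, $p^ew=dz$ for the unit $w=1-p^{M-2e}v$. Modulo $p^{2M-3e}$ the element $w$ is a cocycle, and so $p^e=d(zw^{-1})$.

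We have thus replaced $M$ by $2M-3e>M$, without changing $e$ or the reduction modulo $p^{M-e}$. Iterate, and apply the Grothendieck existence theorem.

(2) The obstruction is a Bockstein class in $\mathrm{Ext}^1(Q,Q')$, and passing from $M$ to $M-e$ multiplies it by $p^e$.
\end{proof}

\subsection{The congruence}\label{ss:congruence}

Write $\cL=\cA_1\otimes\cA_2^{-1}$, where each $\cA_i$ is generated by $t$ global sections. These define a map $\psi:Y\to P=\mathbb P^{t-1}_\Z\times\mathbb P^{t-1}_\Z$. For a virtual bundle $x$ on $P$ put
\[
G(x)=R\pi_*(\Omega^*\otimes\psi^*x).
\]
As $K_0(P)$ is free and $K_1(P)$ is finite, we may choose elements $g(x)\in\Lambda(G(x)_\Q)$ compatibly with sums and with paths in $K(P)$. Taking $x=\co(j,-j)$ gives elements
\[
g_j\in\Lambda(R(\cL^j)_\Q)\qquad(j\ge0),
\]
which do not depend on $p$.

\begin{proposition}\label{prop:congruence}
Fix $N$, $r\ge2N$, and $k_0\ge0$, and put $j_k=(k_0+k)p^M$. For all large $M$,
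\[
\sum_{k=0}^{2t}(-1)^k\binom{2t}k\,\lambda^{(r)}_{R(\cL^{j_k})}\big(\Phi^{-r}g_{p^rj_k}\big)\equiv0\pmod{p^N\fa}.
\]
\end{proposition}

\begin{proof}
In the Laurent polynomial ring on the symbols $\cA_1$ and $\cA_2$, the element $X=\cL^{k_0}(1-\cL)^{2t}$ lies in the ideal generated by the $(1-\cA_i^{-1})^t$. Fix an expression
\begin{equation}\label{X}
X=\sum_\nu\pm\,\cN_\nu\,(1-\cA_{i_\nu}^{-1})^t
\end{equation}
with each $\cN_\nu$ a monomial. Only finitely many monomials $\cN$ occur when it is expanded.

The $p^M$-th powers of the generating sections of $\cA_{i_\nu}$ define an exact Koszul complex of crystals over $\Z/p^M$. We twist it by $\cN_\nu^{p^M}$. From these complexes we construct three paths, using each time the same formal cancellation of terms in \eqref{X}.

First, the pushforward of the $\nu$-th Koszul complex is a filtration of the zero crystal, whose graded pieces are shifts of sums of the $R_M(\cN)$. So we obtain a path $\kappa_R$ of virtual crystals from $R_M(X)$ to $0$.

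Second, let $X'$ be the virtual bundle on $P$ obtained from $X$ by raising each monomial to the power $p^{M+r}$. The Koszul complexes on the $p^{M+r}$-th powers of the coordinates give a path from $X'$ to $0$ in $K(P)$, and hence a path $\kappa_G$ from $G(X')$ to $0$. It carries $g(X')$ to $1$.

Third, the cone of $\Phi^r$ on the $\nu$-th Koszul complex is a filtration of the zero complex on $B_M$, whose graded pieces are shifts of sums of the $C_M(\cN)$. By Lemmas \ref{lem:bounded} and \ref{lem:lift}(1), after reducing the modulus by a bounded amount each $C_M(\cN)$ lifts to a complex $\tilde C(\cN)$ on $B_{\Z_p}$ killed by $p^e$. When $\cN$ is a power of $\cL$, we take for $\tilde C(\cN)$ the cone of $\Phi^r$ over $\Z_p$. Applying Lemma \ref{lem:lift}(2) to the successive attaching maps, we lift each filtered complex at the cost of another bounded reduction. For large $M$ the remaining modulus is at least $p^N$. The lifted total complexes are zero by Nakayama's lemma. We obtain a path $\kappa_C$ from $\tilde C(X)$ to $0$ in the $K$-theory of torsion complexes on $B_{\Z_p}$.

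For each $\cN$, the triangle defining $C_M(\cN)$ and the Hodge filtration give a path in $K(B_N)$
\begin{equation}\label{triangle}
F^{r*}R_M(\cN)+\tilde C(\cN)\simeq R\pi_*\big(\Omega^*\otimes\cN^{p^{M+r}}\big).
\end{equation}
The triangle and the Hodge filtration are both functorial for the Koszul differentials. Hence \eqref{triangle} carries $F^{r*}\kappa_R+\kappa_C$ to $\kappa_G$.

Only powers of $\cL$ occur in $X$ itself. Therefore $R_M(X)$ is the reduction of the virtual crystal
\[
V=\sum_k(-1)^k\binom{2t}kR(\cL^{j_k})
\]
over $\Z_p$, and the path \eqref{triangle} for $X$ is the reduction of a path $F^{r*}V+\tilde C(X)\simeq G(X')$ over $\Z_p$. Together with $\kappa_C$ and $\kappa_G$, this gives a path $\gamma$ from $F^{r*}V$ to $0$ in $K(B_{\Z_p})$ whose reduction modulo $p^N$ is $F^{r*}\kappa_R$.

By Proposition \ref{prop:contraction}, the path $F^{r*}\kappa_R$ carries $\tau_r(V)$ to $0$. So $\lambda^{(r)}_V$ vanishes modulo $p^N\fa$ on the element of $\Lambda(F^{r*}V)$ defined by $\gamma$. As $\kappa_C$ becomes trivial over $\Q_p$, that element is $\Phi^{-r}g(X')$. Now apply Lemma \ref{lem:additive}.
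\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
For $j\ge0$, one passes from $\cL_j$ to $\cL^j$ by steps as in Lemma \ref{lem:step}, each with $x_i>0$. We use the inclusion to regard $g_j$ as an element of $\Lambda(V_j)$.

Composing the $\theta_i$ in a fixed order gives a path $\theta$ from $G(x)$ to $G(x(m,-m))$, natural and additive in $x$. The ratio of $g(x(m,-m))$ to $\theta g(x)$ is then a homomorphism $K_0(P)\to\Q^\times\otimes\Q$, whose value at $\co(j,-j)$ is a polynomial function of $j$. Write this value as $w(j+m)/w(j)$, with $w:\Z\to\Q^\times\otimes\Q$ a polynomial function. By Lemma \ref{lem:step}(1),
\begin{equation}\label{beta}
\lambda_p(g_j)=\beta(j)+\log_pw(j)+\sum_ie_i\cdot\Sigma\phi_1(1+ja_i/m)
\end{equation}
for a function $\beta$ of period $m$. The last two terms are $p$-adically continuous in $j$. We claim that $\beta$ is constant.

Fix $N$. Choose $r$ large, with $p^r\equiv1\pmod m$, so that $\lambda^{(r)}\equiv\lambda_p\pmod{p^N\fa}$ for the finitely many crystals $R(\cL_j)$. By Lemmas \ref{lem:step}(3) and \ref{lem:torsion}, we may assume that the same holds for all the crystals $R(\cL^j)$ with $j\ge0$. By Lemma \ref{lem:K1}, Proposition \ref{prop:congruence} now reads
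\[
\sum_k(-1)^k\binom{2t}k\lambda_p\big(g_{(k_0+k)p^{M+r}}\big)\equiv0\pmod{p^N\fa}.
\]
Let $M\to\infty$ with $p^M\equiv1\pmod m$. The indices tend to $0$ in $\Z_p$, so the continuous terms of \eqref{beta} drop out, leaving
\[
\sum_k(-1)^k\binom{2t}k\beta(k_0+k)\equiv0\pmod{p^N\fa}.
\]
As $N$ and $k_0$ were arbitrary, $\beta$ is a polynomial. Being periodic, it is constant.

The formula for $h(V_j)$ follows from \eqref{beta}, since $\log_p w(j)$ and the values of $\phi_1$ at rational numbers vanish in $\cR_S$. Similarly, the function $b(\cL^j)+\sum e_i\cdot\Sigma\phi_0(1+ja_i/m)$ is a polynomial in $j$, and is periodic by Lemma \ref{lem:step}(2). It is therefore constant, and another use of Lemma \ref{lem:step}(2) gives the formula for $b(\cL_j)$.
\end{proof}

\subsection{Kubota-Leopoldt $L$-functions}

\begin{corollary}\label{cor:L}
Let $\chi$ be a primitive character of conductor dividing $m$, with $\chi(-1)=(-1)^n$. Suppose $f:\Z/m\to\bar\Q$ has sum $0$, and satisfies $f(uj)=\chi(u)f(j)$ for all $u\in(\Z/m)^\times$. Then
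\[
\sum_jf(j)\,h(V_j)=\LL(n,\chi)\sum_jf(j)\,b(\cL_j)\qquad\text{in }\cR_S\otimes\bar\Q .
\]
\end{corollary}

\begin{proof}
Define a measure on $\Z_p$ by $I(\phi)=-\sum_{j=1}^mf(j)\,\Sigma\phi(j/m)$. The pushforward of $f$ along $j\mapsto ja_i$ satisfies the same hypotheses as $f$, so by Theorem \ref{thm:covers} it suffices to prove $-I(\phi_1)=\LL(n,\chi)I(\phi_0)$.

The transform $I(T^{my})$ is the rational function $\sum_{j\ge1}f(j)T^j$. It follows that $I(y^k)=m^{-k}L(-k,f)$, where $L(s,f)=\sum f(j)j^{-s}$. From $f(pj)=\chi(p)f(j)$ we get $\int_{p\Z_p}\phi\,dI=\chi(p)I(\phi(py))$. Since $\log_pp=0$, this gives
\[
\int_{\Z_p^\times}\phi_i\,dI=(1-\chi(p)p^{n-1})\,I(\phi_i)\qquad(i=0,1).
\]
We have $m^sL(s,f)=L(s,\chi)\sum_{k\mid m}q_kk^s$ for some $q_k\in\bar\Q$. Writing $\langle y\rangle=y/\varpi(y)$, the interpolation property of $L_p$ yields
\[
\int_{\Z_p^\times}y^{n-1}\langle y\rangle^{-s}dI=L_p(1-n+s,\chi\varpi^n)\sum_{k\mid m}q_kk^{1-n}\langle k\rangle^s .
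\]
Differentiating at $s=0$ and dividing by the Euler factor, we find
\[
-I(\phi_1)=\LL(n,\chi)\,I(\phi_0)+L(1-n,\chi)\sum_{k\mid m}q_kk^{1-n}\log_pk .
\]
The last term vanishes in $\cR_S\otimes\bar\Q$.
\end{proof}

\section{Abelian schemes}\label{s:abelian}

Let $A\to B$ be a semi-abelian scheme with $\co_E$-action, as in Theorem \ref{A}. When $\Delta\neq\emptyset$ we enlarge $S$ as needed. The bundle $H$ is a locally free crystal with a Frobenius isogeny (see \S1.3 of \cite{MP} for the logarithmic case), and Frobenius permutes the $H_\sigma$. Thus $h(H_\sigma)$ is defined, and Lemma \ref{lem:universal} applies.

\subsection{Quotients by roots of unity}

\begin{proposition}\label{prop:model}
Suppose that $E=\Q(\mu_m)$, and that $A$ has relative dimension at least $2$. After a base change as in Lemma \ref{lem:descent}, there is a triple $(Y,D,\cL)$ as in \S\ref{ss:setup} with the following property. Over $B\smallsetminus\Delta$, the complement of $D$ in the cover $Y'$ is the locus $A\smallsetminus Z$ where $\mu_m$ acts freely, and $Z$ is a disjoint union of torsion sections. If $\Delta=\emptyset$, the base change is finite \'etale and $S$ is unchanged.
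\end{proposition}

\begin{proof}
We may assume that $A[m]$ is constant over $B\smallsetminus\Delta$. We first find a projective, log smooth, saturated $\mu_m$-equivariant model $\bar A\to B$ whose non-free locus $Z$ is finite \'etale over $B$, and lies in the open set where $\bar A\to B$ is strict. If $\Delta=\emptyset$ we take $\bar A=A$.

Otherwise we work over $\Q$ and spread out. A $\mu_m$-invariant polarization and a level structure map $B\smallsetminus\Delta$ to a Shimura variety of PEL type. The universal abelian scheme has projective toroidal compactifications, log smooth over one of the Shimura variety and functorial in the cone decomposition, whose relative logarithmic differentials are pulled back from the Hodge bundle. See \cite{Pink}, and also Chapter VI of \cite{FC} and \cite{Lan}. Take the common refinement of the $\mu_m$-translates of a cone decomposition, and subdivide barycentrically. Then $\mu_m$ acts, and the stabilizer of a point acts trivially on the characteristic monoid there. After an alteration of $B$ we may pull this model back as a fine saturated log scheme, and by \S\S4--5 of \cite{AK} we may assume that the pullback $\bar A\to B$ is saturated.

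Suppose $\zeta\in\mu_m$ is nontrivial and fixes a geometric point $y$. Then $\zeta-1$ is invertible on the fiber of the relative logarithmic differentials at $y$. This fiber surjects onto the relative characteristic group tensored with the residue field, on which $\zeta$ is trivial. So the relative characteristic group is torsion, and hence zero because $\bar A\to B$ is saturated. Thus $\bar A\to B$ is strict and smooth at $y$, and the fixed locus of $\zeta$ is \'etale there. This gives the required model.

Now apply Bergh's destackification, Theorem 1.2 of \cite{Ber}, to the stack quotient of the strict locus by $\mu_m$. For a smooth tame stack with diagonalizable stabilizers over any quasi-compact base, it provides a sequence of blow-ups and root constructions whose coarse space is smooth over the base, with relative simple normal crossing exceptional divisor. We obtain a projective modification $Y\to\bar A/\mu_m$ that is an isomorphism away from $Z$. As $\bar A/\mu_m$ is singular along every component of $Z/\mu_m$, the exceptional divisor $D$ is the full preimage of $Z/\mu_m$. Finally, the $\mu_m$-torsor $\bar A\smallsetminus Z\to Y\smallsetminus D$ defines a line bundle with trivial $m$-th power. Let $\cL$ be an extension of it to $Y$ with all $a_i\ge0$.
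\end{proof}

\subsection{The Maillot-R\"ossler formula}

\begin{theorem}\label{thm:abelian}
If $\chi$ is a character of $\Gal(E/\Q)$ with $\chi(-1)=(-1)^n$, then
\[
\sum_\sigma\chi(\sigma)\,h(H_\sigma)=\LL(n,\chi)\sum_\sigma\chi(\sigma)\,\delta(\omega_\sigma).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem:descent} we are free to make base changes as in Proposition \ref{prop:model}. Replace $E$ by the subfield cut out by $\chi$. Let $m$ be the conductor of $\chi$, or $m=2$ if $\chi$ is trivial. Adjoining $\mu_m$ to $B$ and replacing $A$ by $A\otimes_{\co_E}\Z[\mu_m]$ multiplies both sides by the same positive integer. So we may assume $E=\Q(\mu_m)$, and index the eigenbundles by $u\in(\Z/m)^\times$.

For a virtual representation $x$ of $\prod\GL(H_u)$, the bundle $x(H)$ has a Hodge filtration. Put
\begin{equation}\label{defect}
\epsilon(x)=h(x(H))-\LL(n,\chi)\sum_qq\,\delta(\mathrm{gr}^qx(H)).
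\end{equation}
The class $\sum q\,\ch_{n-1}(\mathrm{gr}^qx(H))$ is the sum of the derivatives of $\ch_n(x)$ with respect to the Chern roots of $\omega$. Together with Lemma \ref{lem:universal}, this shows that $\epsilon(x)$ is a linear function of the polynomial $\ch_n(x)$. We must prove that $\sum\chi(u)\epsilon(H_u)=0$.

Apply Proposition \ref{prop:model} to $A^k$, for $2\le k\le n+2$. The cohomology sheaves of $V_j$ have nilpotent residues, and their Hodge filtrations are by subbundles. They are therefore the canonical extensions of the eigenspaces of the cohomology of $A^k\smallsetminus Z$. We normalize the action so that $V_j$ and $H_u$ have weights $j$ and $u$. By the Gysin sequence, which is strict for the Hodge filtrations, $V_j$ differs by a constant filtered connection from the weight $j$ part $x_{k,j}(H)$ of $\sum_i(-1)^i\bigwedge^i(H^{\oplus k})$. Constant filtered connections contribute nothing to \eqref{defect}.

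Fix a primitive $m$-th root of unity $z\in\bar\Q$, and put $f(j)=\sum_v\bar\chi(v)z^{vj}$, the sum being over $v\in(\Z/m)^\times$. Corollary \ref{cor:L} gives
\begin{equation}\label{vanishing}
\sum_v\bar\chi(v)\,\epsilon\Big(\sum_jz^{vj}x_{k,j}\Big)=0 .
\end{equation}
If $y$ runs over the Chern roots of $H_u$, the Chern character of the inner sum is
\[
\prod_u\prod_y(1-z^{uv}e^y)^k
=\Theta^k\exp\Big(-k\sum_u\sum_{i\ge1}\mathrm{Li}_{1-i}(z^{uv})\,\ch_i(H_u)\Big),
\]
where $\Theta=\prod_u(1-z^u)^{\mathrm{rank}H_u}\ne0$. Here we have used that all the $H_u$ have the same rank. After division by $\Theta^k$, the left side of \eqref{vanishing} is a polynomial in $k$ of degree at most $n$ with $n+1$ zeros. The vanishing of its linear coefficient reads
\[
\Big(\sum_v\bar\chi(v)\,\mathrm{Li}_{1-n}(z^v)\Big)\cdot\sum_u\chi(u)\,\epsilon(H_u)=0 .
\]
The first factor is a Gauss sum times $L(1-n,\chi)$ if $\chi$ is nontrivial, and is $(2^n-1)\zeta(1-n)$ if $\chi$ is trivial. In either case it is nonzero.
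\end{proof}

\subsection{Smooth projective families}

For the trivial character, the group structure is not needed.

\begin{theorem}\label{thm:families}
Suppose that $\Delta=\emptyset$ and $n$ is even. Let $\rho:X\to B$ be smooth and projective, with locally free de Rham cohomology sheaves $H^i$. Then
\[
\sum_i(-1)^ih(H^i)=\LL(n,1)\sum_{i,q}(-1)^{i+q}\,q\,\delta\big(R^i\rho_*\Omega^q_{X/B}\big).
\]
\end{theorem}

\begin{proof}
Blow up the diagonal of $X\times_BX$, and let $Y$ be the quotient by the involution exchanging the factors. It is smooth over $B$, and the double cover is branched along a smooth divisor. Put $x=\sum(-1)^iH^i$. The K\"unneth formula and the Gysin sequence give $V_0-V_1=\psi^2x-x$, where $\psi^2$ is the Adams operation. This respects Hodge filtrations up to a Tate twist of the last term, which is harmless as $\delta(x)=0$. Define $\epsilon$ as in \eqref{defect}, using the bundles $H^i$. Corollary \ref{cor:L} with $f(j)=(-1)^j$ gives $\epsilon(\psi^2x-x)=0$. As $\ch_n(\psi^2x)=2^n\ch_n(x)$, we conclude that $\epsilon(x)=0$.
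\end{proof}

\section{$p$-adic arithmetic volumes of Shimura varieties}\label{s:volumes}

Let $E$ be an abelian number field. Consider a moduli space of polarized abelian varieties with $\co_E$-action and neat level structure, where the Rosati involution induces complex conjugation on $E$. This is a Hilbert-Siegel variety if $E$ is totally real, and a unitary Shimura variety, of any signature, if $E$ is CM. For $S$ large, let $B$ be a smooth projective toroidal compactification over $\co_E[1/S]$, with its universal semi-abelian scheme \cite{FC,Lan}.

\subsection{The definition}

If $E$ is totally real, let $\mathscr A$ be the polynomial ring over $\Q$ on the Chern classes of the $\omega_\sigma$, and interpret $H_\sigma$ as $\omega_\sigma\oplus\omega_\sigma^\vee$. If $E$ is CM, let $\sigma$ run over a CM type, and let $\mathscr A$ be the polynomial ring on the Chern classes of the $\omega_\sigma$ and $H_\sigma/\omega_\sigma$, modulo the $\ch_1(H_\sigma)$. Passing to this quotient amounts to twisting by rational powers of the torsion line bundles $\det H_\sigma$, which does not change $\mathcal K$.

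The classes $\ch_n(H_\sigma)$ with $2\le n\le\mathrm{rank}\,H_\sigma$, where $n$ is even if $E$ is real, form a regular sequence in $\mathscr A$. The quotient is the cohomology ring of the compact dual, which vanishes above degree $d$. Hence every $P\in\mathscr A$ of degree $d+1$ can be written as
\begin{equation}\label{expand}
P=\sum_{\sigma,n}\ch_n(H_\sigma)\,P_{\sigma,n},
\end{equation}
and the $P_{\sigma,n}$ are unique modulo the regular sequence. The identity \eqref{expand} holds on the classifying space, and so identifies the intersection line of $P$ with the product of the lines $\langle\ch_n(H_\sigma)\cdot P_{\sigma,n}\rangle$. Each of these has a logarithm $\lambda_p$.

\begin{definition}
The \emph{$p$-adic arithmetic degree} of $P$ is
\[
\adeg(P)=\sum_{\sigma,n}\adeg\big(\ach_n(H_\sigma)\cdot P_{\sigma,n}\big)\in\cR_S .
\]
The \emph{$p$-adic arithmetic volume} is $\avol(\mathcal K)=\adeg(c_1(\mathcal K)^{d+1})$, and similarly for rational powers of $\mathcal K$.
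\end{definition}

\subsection{The volume formula}

For $\tau\in\Gal(E/\Q)$, set
\[
\LL_n(\tau)=\frac1{[E:\Q]}\sum_{\chi(-1)=(-1)^n}\chi(\tau)\,\LL(n,\chi)\in\cR_S,
\]
where $\chi$ runs over characters of $\Gal(E/\Q)$.

\begin{theorem}\label{thm:volume}
For $S$ sufficiently large,
\[
\adeg(P)=-\sum_{\sigma,n}\ \sum_{\tau\in\Gal(E/\Q)}\LL_n(\sigma^{-1}\tau)\,\deg\big(\ch_{n-1}(\omega_\tau)\,P_{\sigma,n}\big).
\]
In particular, $\adeg(P)$ is independent of the expression \eqref{expand} and of the trace data.
\end{theorem}

\begin{proof}
The polarization gives $H_{\bar\sigma}\cong H_\sigma^\vee$, so Lemma \ref{lem:universal} shows that $h(H_{\bar\sigma})=(-1)^nh(H_\sigma)$. Thus $\sum\chi(\sigma)h(H_\sigma)=0$ when $\chi(-1)\ne(-1)^n$. By Theorem \ref{thm:abelian} and Fourier inversion,
\begin{equation}\label{inverted}
h(H_\sigma)=\sum_\tau\LL_n(\sigma^{-1}\tau)\,\delta(\omega_\tau).
\end{equation}
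Take $c=P_{\sigma,n}$ and sum. The last claim holds because the classes $\ch_n(H_\sigma)$ are numerically trivial.
\end{proof}

\begin{corollary}\label{cor:examples}
The formulas of Theorem \ref{B} hold.
\end{corollary}

\begin{proof}
Part (2) is the case $E=\Q$. For (1), choose $\sigma$ so that $\omega_\sigma$ has rank one, and put $y=c_1(\omega_\sigma)$. Then $c_1(\mathcal K)=(d+1)y$ in $\mathscr A$. As $y$ is a Chern root of $H_\sigma$, Newton's identities give
\[
y^{d+1}\equiv\sum_{n=2}^{d+1}(n-1)!\,\ch_n(H_\sigma)\,y^{d+1-n}
\]
modulo the square of the ideal generated by the regular sequence. Since $\omega_{\bar\sigma}$ is dual to $H_\sigma/\omega_\sigma$, we have $\delta(\omega_{\bar\sigma})=(-1)^n\delta(\omega_\sigma)$, and \eqref{inverted} becomes $h(H_\sigma)=\LL(n,\chi^n)\delta(\omega_\sigma)$. For $c=(n-1)!\,y^{d+1-n}$ we have $\delta(\omega_\sigma)=\deg(y^d)$. Hence
\[
\adeg(y^{d+1})=-\deg(y^d)\sum_{n=2}^{d+1}\LL(n,\chi^n),
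\]
and we multiply by $(d+1)^{d+1}$.
\end{proof}

For example, the modular curve has $\avol(\omega)=-\deg(\omega)\LL(2,1)$, which is the $p$-adic form of the formula of Bost and K\"uhn. In genus $2$ one has $P_1\equiv4c_2(\omega)$ and $P_2=-24$, so that
\[
\avol(\det\omega)=-2\deg\big(c_1(\omega)^3\big)\big(\LL(2,1)+\LL(4,1)\big),
\]
in parallel with the archimedean formula of \cite{JvP}.

\end{document}
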